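\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bH}{\mathbb H}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fc}{\mathfrak c}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
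\newcommand{\cQ}{\mathcal Q}
\newcommand{\cY}{\mathcal Y}
\newcommand{\ani}{\mathrm{ani}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\rig}{\mathbin{\mkern-6mu\fatslash}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}

\title{Topological Mirror Symmetry for Split Real Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the analogue for split real groups of the topological mirror symmetry of Hausel and Thaddeus. For any pair of Langlands dual semisimple groups, the Hitchin maps of the two split real forms have isomorphic direct images over the anisotropic locus. In particular, the moduli spaces of real Higgs bundles with generic residues at an even number of punctures have the same Betti numbers and the same $E$-polynomial. No stringy correction is needed. The duality exchanges characteristic classes with characters of the center.
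\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $G$ be a connected semisimple group over $\C$ with Langlands dual $\check G$. Let $C$ be a smooth, connected, projective curve of genus $g$, and let $L$ be a line bundle on $C$ of even, positive degree. We assume that $L=K_C$ or that $\deg L>2g-2$. The stacks of $L$-twisted Higgs bundles for $G$ and $\check G$ fiber over a common affine space $A$, and their generic fibers are dual \cite{HT,DP}. Hausel and Thaddeus conjectured that this duality is reflected in an equality of stringy Hodge numbers \cite{HT}. For $\SL_n$ and $\PGL_n$ in coprime degree, the conjecture was proved by Groechenig, Wyss, and Ziegler \cite{GWZ1}, with later proofs in \cite{LW,MS}. For general $G$, Groechenig, Wyss, and Ziegler proved a point counting version over the anisotropic locus $A^{\ani}\subset A$, and deduced from it Ng\^o's geometric stabilization theorem \cite{GWZ2,Ngo}.

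We are concerned with the same problem for real groups. Let $\theta$ be an involution of $G$ which inverts a maximal torus $T$. Put $H=G^\theta$, and write $\fg=\fh\oplus\fp$ for the eigenspace decomposition. A Higgs bundle for the split real form $G(\R)$ is an $H$-torsor $E_H$ on $C$ together with a section of $(E_H\times^H\fp)\otimes L$. These objects were introduced by Hitchin to study representations of surface groups in $G(\R)$ \cite{Hit87,Hit92}. We write $N$ for the coarse moduli space of those which lie over $A^{\ani}$, and $\check N$ for the corresponding space for $\check G(\R)$. We then have two proper maps
\[
N\xrightarrow{\ h\ }A^{\ani}\xleftarrow{\ \check h\ }\check N .
\]

There is some evidence for a duality between these spaces. The generic fibers of $h$ consist of points of order two in the complex Hitchin fibers \cite{Sch13}, and the spectral data for $\Sp(2n,\R)$ and $\SO(n,n+1)$ were compared in \cite{Sch18,BS19}. Moreover, the character varieties of a closed surface of genus $g\ge2$ in $\SL(2,\R)$ and in $\PGL(2,\R)$ both have $2^{2g+1}+2g-3$ connected components \cite{Gol,Xia}, although the components are indexed by quite different invariants. Beyond rank one, however, the special fibers of $h$ can have positive dimension, and to our knowledge no comparison of the cohomology of $N$ and $\check N$ was known. Our main result is the following.

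\begin{thm}[See Theorem \ref{thm: main}]\label{thm: intro}
There is an isomorphism $Rh_*\Q\simeq R\check h_*\Q$ of constructible complexes on $A^{\ani}$. For every locally closed subvariety $S\subset A^{\ani}$, the varieties $h^{-1}(S)$ and $\check h^{-1}(S)$ have the same Betti numbers and the same $E$-polynomial.
\end{thm}

In contrast with the complex case, this is a statement about ordinary cohomology, with no twisted sectors and no gerbes. It is also different from the duality of branes proposed in \cite{BS16}, which pairs a real form of $G$ with a complex subgroup of $\check G$.

When the Higgs field has poles with generic residues, the anisotropy condition is automatic, and the theorem applies to entire moduli spaces.

\begin{cor}[See Corollary \ref{cor: residues}]\label{cor: intro}
Let $D\neq0$ be a reduced effective divisor of even degree with $\deg K_C(D)>0$. Then the moduli spaces of $G(\R)$-Higgs bundles and of $\check G(\R)$-Higgs bundles with simple poles along $D$ and fixed generic residues have the same Betti numbers and the same $E$-polynomial.
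\end{cor}

The duality can be refined. The space $N$ is a disjoint union of subspaces $N^c$, indexed by the topological type $c\in\pi_1(G)[2]$ of the underlying $G$-bundle. The center $Z$ of $G$ acts on each $N^c$ through $Z/Z^2$, and the characters of $Z/Z^2$ are the elements $\check c\in\pi_1(\check G)[2]$. Let $K_{c,\check c}$ be the $\check c$-isotypic summand of $Rh_*\Q_{N^c}$. Define $\check K_{\check c,c}$ in the same way for $\check G$.

\begin{thm}[See Theorem \ref{thm: main}]\label{thm: intro refined}
For all $c$ and $\check c$, we have $K_{c,\check c}\simeq\check K_{\check c,c}$.
\end{thm}

We make no claim over the complement of $A^{\ani}$. For $L=K_C$, our results therefore concern an open subset of the character variety of the closed surface. The isomorphisms we obtain are not canonical. The parity assumption on $L$ is necessary; see Remark \ref{rem: parity}.

The proof uses integration over a local field, following \cite{GWZ1,GWZ2}. That method does not apply to $N$ directly, since $h$ is generically finite and is not an abelian fibration. Instead, we regard real Higgs bundles as the fixed points of an involution $\iota$ of the stack of complex Higgs bundles, and we twist this stack by $\iota$ along a \emph{ramified} quadratic extension of a local field. The volume of the twist over a residue disc in $A$ counts the points of a fiber of $h$ (Proposition \ref{prop: volume}). On the other hand, the generic fibers of the twists for $G$ and $\check G$ are still dual, and so they have the same volume (Proposition \ref{prop: fiber volumes}).

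The first of these steps is a variant of the orbifold volume formula of \cite{DL,Yas,GWZ2}. The link between tamely ramified twists and fixed loci is familiar from the work of Edixhoven \cite{Edi}. The use of Tate duality in the second step is the idea of \cite{GWZ1}. What is special to the split real form is Proposition \ref{prop: fixed}: every isomorphism between a point and its image under $\iota$ is an involution, and all of these involutions have the same eigenvalues on tangent spaces. This is the reason that no stringy correction appears.

\section{Background on the Hitchin Fibration}

In this section, we collect the facts about complex Higgs bundles that we will need. Our main reference is \cite{Ngo}.

\subsection{Conventions}

We let $W$ be the Weyl group of $(G,T)$, $n$ the rank of $G$, and $r$ the number of positive roots. A check denotes the corresponding object for $\check G$. We have $\pi_1(G)=X^*(\check Z)$ and $\pi_1(\check G)=X^*(Z)$.

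Fix a $W$-equivariant isogeny $\nu\colon T\to\check T$. Its differential identifies $\ft$ with $\check\ft$, and hence identifies $\fc=\ft/W$ with $\check\fc$. The common Hitchin base is $A=H^0(C,\fc_L)$, where the subscript denotes the twist by $L$. The following holds throughout, except in Remark \ref{rem: parity}.

\begin{assumption}\label{ass}
We have $L=L_0^{\otimes2}$ with $\deg L_0>0$, and either $L=K_C$ or $\deg L\ge2g$.
\end{assumption}

For $a\in A$, the cameral cover $\widetilde C_a\to C$ is the pullback of $\ft_L\to\fc_L$ along $a$. We call $a$ \emph{anisotropic} if this cover is generically \'etale and its monodromy group $W_a\subset W$ satisfies $\ft^{W_a}=0$. Such points form an open subset $A^{\ani}$. We let $A^\diamondsuit$ be the open set of sections which meet the discriminant divisor transversally. Both subsets are the same for $G$ and $\check G$.

\subsection{The Anisotropic Locus}

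Let $\cM\to A^{\ani}$ be the stack of pairs $(E,\varphi)$ with anisotropic characteristic, where $E$ is a $G$-torsor on $C$ and $\varphi\in H^0(C,\ad E\otimes L)$. Let $\cM^{\reg}$ be the open substack on which $\varphi$ is regular at every point of $C$. Let $J\to\fc$ be the group scheme of regular centralizers, $J_a$ its pull-back to $C$ along $a$, and $\cP\to A^{\ani}$ the Picard stack of $J_a$-torsors.

\begin{thm}[{\cite{Fal}; \cite[\S\S4, 6.1]{Ngo}}]\label{thm: background}\leavevmode
\begin{enumerate}
\item The stack $\cM$ is a smooth, separated Deligne--Mumford stack, proper over $A^{\ani}$. At every point, the deformation complex $[\ad E\to\ad E\otimes L]$ has hypercohomology only in degree one.
\item The stack $\cP$ is smooth over $A^{\ani}$, and $\cM^{\reg}$ is a $\cP$-torsor. It is dense in every fiber of $\cM\to A^{\ani}$.
\item The set $A^\diamondsuit$ is a nonempty open subset of $A^{\ani}$, over which $\cM=\cM^{\reg}$. Over $A^\diamondsuit$, the Picard stack $\cP$ has a filtration with graded pieces the classifying stack of $Z$, an abelian scheme $B$, and $\pi_1(G)$. The last piece records the change in the topological type of $E$.
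\end{enumerate}
\end{thm}

\begin{rem}
Ng\^o assumes that $\deg L>2g$. In characteristic zero, the proofs apply under Assumption \ref{ass}. Indeed, $L$ is globally generated, so that $A^\diamondsuit\neq\emptyset$ by Bertini's theorem. Cameral covers are connected because $\deg L>0$. The obstruction space vanishes when $\deg L>2g-2$; when $L=K_C$, it is dual to the space of infinitesimal automorphisms, which is zero over $A^{\ani}$. Anisotropic Higgs bundles are stable, so properness is semistable reduction. Finally, the density of $\cM^{\reg}$ follows from the corresponding local statement for affine Springer fibers.
\end{rem}

\begin{thm}[{\cite{DP}; \cite[\S3]{CZ} for arbitrary $L$}]\label{thm: duality}
Over $A^\diamondsuit$, the Picard stack $\check\cP$ is dual to $\cP$; that is, $\check\cP\simeq\underline{\mathrm{Hom}}(\cP,[*/\Gm])$. The duality exchanges the two filtrations of Theorem \ref{thm: background}(3). On graded pieces, it identifies $\check B$ with the dual abelian scheme of $B$, and it gives, up to sign, the natural pairings of $Z$ with $\pi_1(\check G)$ and of $\pi_1(G)$ with $\check Z$.
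\end{thm}

\subsection{Volume Forms}

The next two lemmas follow \cite[\S4.18]{Ngo} and \cite{GWZ2}. We include the proofs for completeness.

\begin{lem}\label{lem: isogeny}
There is a homomorphism $\cP\to\check\cP$ which is an isomorphism on relative Lie algebras over all of $A^{\ani}$. In particular, it induces an isogeny $B\to\check B$ over $A^\diamondsuit$.
\end{lem}

\begin{proof}
By \cite{DG} and \cite[\S2.4]{Ngo}, $J_a$ is an open subgroup of the group scheme of $W$-equivariant maps $f\colon\widetilde C_a\to T$. For a root $\alpha$, the function $\alpha\circ f$ takes the values $\pm1$ on the fixed locus of the reflection $s_\alpha$, and $J_a$ is defined by excluding the value $-1$. Therefore $f\mapsto(\nu\circ f)^2$ sends $J_a$ to $\check J_a$. This map is an isomorphism on Lie algebras, and $\Lie\cP_a=H^1(C,\Lie J_a)$.
\end{proof}

Line bundles on $A^{\ani}$ are trivial, since $A^{\ani}$ is open in an affine space. Fix a generator $\check\eta$ of $\det(\Lie\check\cP)^*$, and let $\eta$ be its pullback to $\det(\Lie\cP)^*$. Fix also a nonzero translation invariant top form $da$ on $A$. We view $\eta$ as an invariant relative top form on the torsor $\cM^{\reg}$.

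\begin{lem}\label{lem: form}
The form $\omega=\eta\wedge da$ extends to a nowhere vanishing top form on $\cM$. Moreover, the preimage of $A^\diamondsuit$ is dense in $\cM$.
\end{lem}

\begin{proof}
The complement of $\cM^{\reg}$ lies over the complement of $A^\diamondsuit$, and is nowhere dense in each fiber. It thus has codimension at least two in the smooth stack $\cM$, which gives the first claim. The second holds because $\cM^{\reg}$ is dense in $\cM$ and smooth over $A^{\ani}$.
\end{proof}

\section{Real Higgs Bundles as Fixed Points}

\subsection{The Involution}

Recall that $\theta$ inverts $T$. Thus $\ft\subset\fp$, $\dim\fh=r$, and $\dim\fp=r+n$. We regard a Higgs field as a $G$-equivariant map $\varphi\colon E\to\fg\otimes L$. Define $\iota(E,\varphi)$ to be the space $E$, with its $G$-action twisted by $\theta$, together with the Higgs field $-\theta\circ\varphi$. This is an action of $\Z/2$ on $\cM$. It covers the identity of $A^{\ani}$, because $-\theta$ is the identity on $\ft$.

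For $x=(E,\varphi)$, an isomorphism $x\to\iota x$ is a map $\sigma\colon E\to E$ over $C$ such that
\begin{equation}\label{eqn: sigma}
\sigma(e\gamma)=\sigma(e)\theta(\gamma)\quad\text{for }\gamma\in G,\qquad\varphi(\sigma e)=-\theta\varphi(e).
\end{equation}
Let $\cN\to A^{\ani}$ be the stack of $G(\R)$-Higgs bundles with anisotropic characteristic.

\begin{prop}\label{prop: fixed}
Let $x$ be a point of $\cM$ and let $\sigma\colon x\to\iota x$ be any isomorphism.
\begin{enumerate}
\item We have $\sigma^2=1$.
\item The stack of all pairs $(x,\sigma)$ is isomorphic to $\cN$.
\item The $(\pm1)$-eigenspaces of $\sigma$ on the tangent space $T_x\cM$ have dimensions
\[
d_+=(r+n)\deg L-n(g-1),\qquad d_-=r\deg L+n(g-1).
\]
\end{enumerate}
In particular, $\cN$ is a smooth Deligne--Mumford stack of pure dimension $d_+$, proper over $A^{\ani}$. The numbers $d_\pm$ are the same for $G$ and $\check G$.
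\end{prop}

\begin{proof}
Suppose first that $x$ is a geometric point. At a general point of $C$ the Higgs field is regular semisimple, so there is a point $e$ in the fiber of $E$ such that $\varphi(e)$ is a regular element of $\ft\otimes L$. By \eqref{eqn: sigma}, $\varphi(\sigma e)=\varphi(e)$. Hence $\sigma e=et$ for some $t\in T$. Writing $t=u^2$ with $u\in T$, we find
\[
\sigma(eu)=etu^{-1}=eu .
\]
So $\sigma$ has a fixed point in the general fiber of $E$. The map $\sigma^2$ is an automorphism of the torsor $E$ which is then trivial on the general fiber, and so $\sigma^2=1$. The same holds in families, since the inertia of $\cM$ is unramified. This proves (1).

For any $e\in E$, write $\sigma e=e\gamma$. Then $\gamma\theta(\gamma)=1$, and changing $e$ within its fiber changes $\gamma$ by $\theta$-twisted conjugation. The twisted conjugacy classes in $\{\gamma:\gamma\theta(\gamma)=1\}$ are open and closed, because $H^1(\Z/2,\fg)=0$. As $C$ is connected, it follows that $\sigma$ has a fixed point in every fiber. The fixed locus $E^\sigma$ is therefore an $H$-torsor, and $\varphi$ takes values in $\fp\otimes L$ on it. This construction works in families, and extension of structure group from $H$ to $G$ is inverse to it. This proves (2).

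Let $\fh_E$ and $\fp_E$ be the bundles associated to $E^\sigma$. The $(+1)$- and $(-1)$-eigenspaces of $\sigma$ on the deformation complex are
\[
[\fh_E\to\fp_E\otimes L]\qquad\text{and}\qquad[\fp_E\to\fh_E\otimes L].
\]
Both $\fh_E$ and $\fp_E$ are self-dual under the Killing form, so they have degree zero. Part (3) now follows from Riemann--Roch and Theorem \ref{thm: background}(1). The first complex is the deformation complex of $\cN$, so $\cN$ is smooth of dimension $d_+$. Finally, $\cN\to\cM$ is a base change of the diagonal of $\cM$ by (2), and hence is finite.
\end{proof}

\begin{lem}\label{lem: inversion}
There is a $\Z/2$-equivariant isomorphism $\cP\simeq\cM^{\reg}$, where $\Z/2$ acts on $\cP$ through the inversion of $J$. It sends the identity to a Higgs bundle of trivial topological type.
\end{lem}

\begin{proof}
Since $\theta$ is split, there is a principal homomorphism $\SL_2\to G$ which sends the diagonal torus into $H$, and whose differential sends the standard nilpotents to elements $e_\pm\in\fp$ \cite{KR}. The centralizers $\fp^{e_-}\subset\fg^{e_-}$ both have dimension $n$. Hence the Kostant section $e_++\fg^{e_-}$ lies in $\fp$. The Hitchin section attached to this Kostant section and to $L_0$ therefore lifts to $\cN$, as in \cite{Hit92}. Its underlying bundle is induced from $\SL_2$, and so is topologically trivial.

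The group scheme $J$ is the centralizer of the Kostant section, and $\theta$ acts on it. Acting on the Hitchin section gives an isomorphism $\cP\simeq\cM^{\reg}$, which is equivariant for this action of $\theta$ and for $\iota$. The centralizer of a regular semisimple element of $\fp$ is $H$-conjugate to $T$, so $\theta$ inverts it. Since $J$ is flat and separated over $\fc$, $\theta$ acts by inversion everywhere.
\end{proof}

\subsection{Characteristic Classes and the Center}\label{subsec: variants}

Let $N$ be the coarse moduli space of $\cN$. It is finite over the coarse moduli space of $\cM$, and so is a quasi-projective variety. The involution $\theta$ acts on $\pi_1(G)$ by $-1$. Hence the topological type $c$ of the $G$-bundle underlying a point of $N$ satisfies $2c=0$.

The center acts on $\cN$ by $z\cdot(x,\sigma)=(x,z\sigma)$. Since $z\sigma z^{-1}=z^2\sigma$, the action on $N$ factors through $Z/Z^2$. This gives the decomposition
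\[
Rh_*\Q=\bigoplus_{c\in\pi_1(G)[2]}\ \bigoplus_{\check c\in\pi_1(\check G)[2]}K_{c,\check c}
\]
from the introduction.

To separate these summands, fix subgroups $\Pi\subset\pi_1(G)$ and $\check\Pi\subset\pi_1(\check G)$. Let $Z_1\subset Z$ be the annihilator of $\check\Pi$. A superscript $\Pi$ will denote the union of those components whose topological type lies in $\Pi$.

\begin{defn}
We put
\[
X=N^\Pi/Z_1,\qquad\cY=\cM^\Pi\rig Z_1,\qquad\cQ=\big(\cP^\Pi\rig Z_1\big)\big|_{A^\diamondsuit}.
\]
Here $\rig\,Z_1$ denotes rigidification \cite[Theorem A.1]{AOV}, which divides all automorphism groups by $Z_1$. We define $\check X$, $\check\cY$, and $\check\cQ$ for $\check G$ by exchanging the roles of $\Pi$ and $\check\Pi$.
\end{defn}

When $\Pi=\pi_1(G)$ and $\check\Pi=\pi_1(\check G)$, we have $X=N$ and $\cY=\cM$. In general, the results above give the following properties.
\begin{enumerate}
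\item[(a)] The stack $\cY$ is a smooth, separated Deligne--Mumford stack, proper over $A^{\ani}$. It carries the involution $\iota$ and the nowhere vanishing top form $\omega$.
\item[(b)] For a geometric point $x$ of $\cY$, let $\Gamma_0=\Aut(x)$, and let $\Gamma_1$ be the set of isomorphisms $x\to\iota x$. Then $\Gamma=\Gamma_0\sqcup\Gamma_1$ is the automorphism group of $x$ in $[\cY/\iota]$. Every element of $\Gamma_1$ is an involution whose eigenspaces on $T_x\cY$ have dimensions $d_\pm$. The points of $X$ over $x$ are the $\Gamma_0$-conjugacy classes in $\Gamma_1$.
\item[(c)] The restriction $\cY^\diamondsuit$ of $\cY$ to $A^\diamondsuit$ is dense in $\cY$. It is isomorphic to $\cQ$, with $\iota$ acting by inversion.
\item[(d)] The Picard stacks $\cQ$ and $\check\cQ$ are dual, compatibly with their filtrations. The graded pieces of $\cQ$ are the classifying stack of $Z/Z_1$, the abelian scheme $B$, and $\Pi$.
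\end{enumerate}

\section{Ramified Twists and Their Volumes}

\subsection{Reduction to Finite Fields}\label{subsec: spreading}

Choose a finitely generated ring $R\subset\C$ over which all of the objects and morphisms above are defined, for both $G$ and $\check G$. After enlarging $R$, we may assume that Lemma \ref{lem: isogeny} and properties (a)--(d) hold in every fiber over $\Spec R$. We may also assume that the following integers are invertible in $R$: the number $2$, the orders of $Z$ and $\check Z$, the degree of the isogeny $B\to\check B$, and the orders of all the groups $\Gamma$. The stacks in question are then tame, so their coarse moduli spaces commute with base change.

For the rest of this section, we fix a homomorphism from $R$ to a finite field $k$ with $q$ elements and characteristic $p$, and we base change everything to $k$. Put
\[
\cO=k\llbracket\varpi\rrbracket,\qquad F=k(\!(\varpi)\!),\qquad F'=F(\sqrt\varpi).
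\]
Let $\varepsilon\colon\Gal(F^s/F)\to\Z/2$ be the character of $F'$, where $F^s$ is a separable closure. We use the absolute value on $F^s$ with $|\varpi|=q^{-1}$.

Let $\cY'\to A^\diamondsuit_F$ be the twist of $\cY^\diamondsuit_F$ by $\iota$ along $F'/F$. Thus $\cY'(F)$ is the groupoid of $F$-points of $[\cY^\diamondsuit/\iota]$ whose underlying $\Z/2$-torsor is identified with $\Spec F'$. By (c), the coarse moduli space $Y'$ of $\cY'$ is smooth over $A_F^\diamondsuit$, and $\cY'\to Y'$ is \'etale. Since $\iota^*\eta=\pm\eta$, the absolute values $|\omega|$ and $|\eta|$ define measures on $Y'(F)$ and on its fibers over $A^\diamondsuit(F)$, respectively.

For $y\in Y'(F)$, let $\mu(y)$ be the mass of the groupoid of lifts of $y$ to $\cY'(F)$, that is, the sum of $1/\#\Aut$ over the isomorphism classes of lifts. For $a\in A^\diamondsuit(F)$, we define
\[
v(a)=\int_{Y'_a(F)}\mu(y)\,|\eta| .
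\]

\subsection{Counting Points on Real Hitchin Fibers}

For $a_0\in A^{\ani}(k)$, let $U(a_0)$ be the set of $a\in A(\cO)\cap A^\diamondsuit(F)$ which reduce to $a_0$.

\begin{prop}\label{prop: volume}
For every $a_0\in A^{\ani}(k)$, we have
\[
\#X_{a_0}(k)=q^{\,d_++d_-/2}\int_{U(a_0)}v(a)\,|da| .
\]
\end{prop}

\begin{proof}
By Fubini's theorem, the integral is that of $\mu\,|\omega|$ over the set of $y\in Y'(F)$ lying above $U(a_0)$. Let $Y$ be the coarse moduli space of $\cY$. Such a point $y$ is an $F'$-point of $Y$ whose Galois conjugate is $\iota y$. By properness it extends to the ring of integers of $F'$. Since $F'/F$ is ramified, its reduction is a point $x_0\in Y_{a_0}(k)$ fixed by $\iota$. It is therefore enough to fix such a point $x_0$, and to show that the integral $I(x_0)$ over those $y$ which reduce to $x_0$ is given by
\begin{equation}\label{eqn: local count}
I(x_0)=q^{-d_+-d_-/2}\cdot\#\{\text{points of }X(k)\text{ over }x_0\}.
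\end{equation}

Gerbes with finite \'etale band over a finite field are neutral, so $x_0$ lifts to a point $x\in\cY(k)$. The automorphism group of $x$ in $[\cY/\iota]$ is a finite \'etale group scheme over $k$ of order prime to $p$. We write $\Gamma=\Gamma_0\sqcup\Gamma_1$ both for this group scheme and for its group of $\bar k$-points. Let $V=T_x\cY$. By the local structure of tame stacks \cite[\S3]{AOV}, and since $\cY$ is smooth, the base change of $[\cY/\iota]$ to the complete local ring of its coarse space at $x_0$ is
\[
[\Spec k\llbracket V\rrbracket/\Gamma].
\]
Here $k\llbracket V\rrbracket$ is the ring of formal power series on $V$, and $\Gamma$ acts linearly. By (a), the pullback of $\omega$ to $\Spec k\llbracket V\rrbracket$ is a unit multiple of a nonzero constant top form on $V$.

The objects of $\cY'(F)$ which reduce to $x_0$ can now be described by Galois descent. Let $\Sigma$ be the set of continuous cocycles $\rho\colon\Gal(F^s/F)\to\Gamma$ which lift $\varepsilon$. For $\rho\in\Sigma$, put
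\[
\Lambda_\rho=\{w\in V\otimes_kF^s\ :\ |w|<1,\ \ \rho(s)\,s(w)=w\text{ for all }s\in\Gal(F^s/F)\}.
\]
Let $\Lambda_\rho^\diamondsuit\subset\Lambda_\rho$ be the subset lying over $A^\diamondsuit$. The groupoid of objects in question is the quotient of $\coprod_\rho\Lambda_\rho^\diamondsuit$ by $\Gamma_0$. Hence $\mu(y)$ is the number of preimages of $y$ in this disjoint union, divided by $\#\Gamma_0$. Each map $\Lambda^\diamondsuit_\rho\to Y'(F)$ is a local analytic isomorphism. By the density in (c), the complement of $\Lambda_\rho^\diamondsuit$ in $\Lambda_\rho$ has measure zero. We conclude that
\begin{equation}\label{eqn: cocycle sum}
I(x_0)=\frac1{\#\Gamma_0}\sum_{\rho\in\Sigma}\vol(\Lambda_\rho),
\end{equation}
where volumes are taken with respect to a nonzero constant top form on $V$.

Every $\rho$ factors through the tame Galois group. This group is generated by a generator $\tau$ of tame inertia and a lift $\phi$ of Frobenius fixing $\sqrt\varpi$, subject to the relation $\phi\tau\phi^{-1}=\tau^q$. Put $\sigma=\rho(\tau)\in\Gamma_1$ and $\gamma=\rho(\phi)\in\Gamma_0$. By (b), $\sigma^q=\sigma$. Thus
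\[
\Sigma=\{(\sigma,\gamma)\in\Gamma_1\times\Gamma_0\ :\ \gamma\,\phi(\sigma)\,\gamma^{-1}=\sigma\}.
\]
A $\Gamma_0$-conjugacy class in $\Gamma_1$ contributes $\#\Gamma_0$ pairs to this set if it is stable under $\phi$, and contributes none otherwise. By (b) again, $\#\Sigma/\#\Gamma_0$ is the number of points of $X(k)$ over $x_0$.

It remains to compute $\vol(\Lambda_\rho)$. The semilinear map $\gamma\phi$ preserves the two eigenspaces of $\sigma$ on $V\otimes\bar k$. Its fixed vectors give $k$-forms $V_\pm$ of these eigenspaces, and
\[
\Lambda_\rho=\big(V_+\otimes_k\varpi\,\cO\big)\oplus\big(V_-\otimes_k\sqrt\varpi\,\cO\big).
\]
A basis of $V_+\oplus V_-$ differs from a basis of $V$ by a matrix over $\bar k$, whose determinant has absolute value one. Hence $\vol(\Lambda_\rho)=q^{-d_+-d_-/2}$ for every $\rho$. Substituting in \eqref{eqn: cocycle sum} gives \eqref{eqn: local count}.
\end{proof}

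\subsection{Duality for the Twisted Fibers}

We will use the following parts of local duality \cite[Chapter I, \S\S2--3]{Mil}. Let $\Delta$ be a finite Galois module over $F$ of order prime to $p$, with Cartier dual $\Delta^D$. Then $H^i(F,\Delta)$ is dual to $H^{2-i}(F,\Delta^D)$, and
\begin{equation}\label{eqn: euler}
\#H^0(F,\Delta)\cdot\#H^2(F,\Delta)=\#H^1(F,\Delta).
\end{equation}
Next, let $P$ be an abelian variety over $F$, with dual $P^\vee$. The group $P(F)$ is the product of an open pro-$p$ subgroup $P(F)_p$ and a finite group of order prime to $p$. For every $i$, the prime-to-$p$ torsion subgroups of $H^i(F,P)$ and $H^{1-i}(F,P^\vee)$ are finite and dual to each other.

\begin{prop}\label{prop: fiber volumes}
For every $a\in A^\diamondsuit(F)$, we have $v(a)=\check v(a)$.
\end{prop}

\begin{proof}
By (c), the fiber $\cY'_a$ is the quadratic twist $\cQ'$ of the Picard stack $\cQ_a$. Following \cite[Expos\'e XVIII, \S1.4]{SGA4}, we regard $\cQ'$ as a complex of sheaves in degrees $-1$ and $0$. It has a filtration with graded pieces
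\[
\Delta_1[1],\qquad B',\qquad\Delta_2 ,
\]
where $\Delta_1$ and $\Delta_2$ are finite of order prime to $p$, and $B'$ is the quadratic twist of $B_a$. The group of isomorphism classes in $\cQ'(F)$ is $\bH^0(F,\cQ')$, and each object has automorphism group $\bH^{-1}(F,\cQ')$. Duality and isogenies commute with inversion. Hence $\cQ'$ and $\check\cQ'$ are dual by (d), and Lemma \ref{lem: isogeny} gives an isogeny $B'\to\check B'$ of degree prime to $p$.

Each cohomology group occurring below is the direct sum of a $\Z_{(p)}$-module and a finite group of order prime to $p$. Passage to the second summand is an exact functor on such groups. Let $b^i$ be the order of this summand in $\bH^i(F,\cQ')$, so that $b^i=1$ unless $-1\le i\le2$. Put
\[
m=\frac{b^0}{b^{-1}},\qquad\chi(\cQ')=\frac{b^0\,b^2}{b^{-1}\,b^1}.
\]
We use the same definition of $\chi$ for the graded pieces. By the filtration, $\bH^0(F,\cQ')$ is the product of $B'(F)_p$ and a group of order $b^0$, while $\bH^{-1}(F,\cQ')$ has order $b^{-1}$. Therefore
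\begin{equation}\label{eqn: v}
v(a)=m\cdot\vol\big(B'(F)_p,|\eta|\big).
\end{equation}
The isogeny restricts to an isomorphism $B'(F)_p\to\check B'(F)_p$, and it pulls back $\check\eta$ to $\eta$. So the second factor in \eqref{eqn: v} is the same for $G$ and $\check G$, and we must show that $m=\check m$.

The duality gives cup product pairings
\[
\bH^i(F,\cQ')\times\bH^{1-i}(F,\check\cQ')\to H^2(F,\Gm)=\Q/\Z .
\]
They are compatible with the long exact sequences of the two filtrations, and on graded pieces they are the pairings of local duality. By the five lemma, they are perfect on the prime-to-$p$ parts. Thus $b^i=\check b^{1-i}$, and so
\[
\chi(\cQ')=m/\check m,\qquad\chi(\check\cQ')=\check m/m .
\]
On the other hand, $\chi$ is multiplicative in exact triangles, and by \eqref{eqn: euler} it is trivial on finite modules of order prime to $p$. Applying this to the two filtrations and to the isogeny, we get
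\[
\chi(\cQ')=\chi(B')=\chi(\check B')=\chi(\check\cQ').
\]
Hence $m^2=\check m^2$. As both numbers are positive, $m=\check m$.
\end{proof}

The set $U(a_0)$, the form $da$, and the integers $d_\pm$ are the same for $G$ and $\check G$. The two propositions therefore give the following.

\begin{cor}\label{cor: counts}
For every homomorphism from $R$ to a finite field $k$, and every $a_0\in A^{\ani}(k)$, we have $\#X_{a_0}(k)=\#\check X_{a_0}(k)$.
\end{cor}

\section{Duality for the Real Hitchin Fibration}

In this section, we return to the complex numbers and prove the results stated in the introduction.

\begin{thm}\label{thm: main}
For all $c\in\pi_1(G)[2]$ and $\check c\in\pi_1(\check G)[2]$, there is an isomorphism $K_{c,\check c}\simeq\check K_{\check c,c}$ on $A^{\ani}$. Consequently, $Rh_*\Q\simeq R\check h_*\Q$. For every locally closed subvariety $S\subset A^{\ani}$, the varieties $h^{-1}(S)$ and $\check h^{-1}(S)$ have the same Betti numbers, the same Betti numbers with compact support, and the same $E$-polynomial.
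\end{thm}

\begin{proof}
Fix $\Pi$ and $\check\Pi$, and let $f\colon X\to A^{\ani}$ and $\check f\colon\check X\to A^{\ani}$ be the Hitchin maps. We first show that
\begin{equation}\label{eqn: f}
Rf_*\Q\simeq R\check f_*\Q .
\end{equation}
Fix a prime $\ell$, which we may assume is invertible in $R$, and work over a finite residue field $k$ of $R$. The variety $X$ is \'etale locally the quotient of a smooth variety by a finite group, so $\overline\Q_\ell$ is a pure complex of weight zero on $X$. Since $f$ is proper, $K=Rf_*\overline\Q_\ell$ is also pure of weight zero, and ${}^{\mathrm p}H^i(K)$ is pure of weight $i$ \cite[5.1.14, 5.4.4]{BBD}. The same holds for $\check K=R\check f_*\overline\Q_\ell$.

By Corollary \ref{cor: counts}, $K$ and $\check K$ have the same Frobenius trace functions over all finite extensions of $k$. They therefore have the same class in the Grothendieck group of perverse sheaves \cite[Th\'eor\`eme 1.1.2]{Lau}. Separating weights, we see that ${}^{\mathrm p}H^i(K)$ and ${}^{\mathrm p}H^i(\check K)$ have the same semisimplification for each $i$. Over $\bar k$, these perverse sheaves are semisimple, and each of $K$ and $\check K$ is the direct sum of its shifted perverse cohomology sheaves \cite[5.3.8, 5.4.5]{BBD}. Hence $K\simeq\check K$ over $\bar k$.

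For $R$ sufficiently large, \cite[\S6.1]{BBD} transports this isomorphism to $\C$, and proves \eqref{eqn: f} with coefficients in $\overline\Q_\ell$. The isomorphisms form a Zariski open subset of the finite-dimensional space $\mathrm{Hom}(Rf_*\Q,R\check f_*\Q)\otimes\overline\Q_\ell$. This subset is nonempty, so it contains a rational point. This proves \eqref{eqn: f}.

A character of $Z$ is trivial on $Z_1$ exactly when it lies in $\check\Pi$. Thus \eqref{eqn: f} states that
\[
\bigoplus_{c\in\Pi[2],\ \check c\in\check\Pi[2]}K_{c,\check c}\ \simeq\bigoplus_{c\in\Pi[2],\ \check c\in\check\Pi[2]}\check K_{\check c,c}.
\]
Direct summands may be cancelled, by the Krull--Schmidt property. Taking in turn
\[
(\Pi,\check\Pi)=(0,0),\quad(\langle c\rangle,0),\quad(0,\langle\check c\rangle),\quad(\langle c\rangle,\langle\check c\rangle),
\]
and using that $c$ and $\check c$ have order at most two, we obtain $K_{c,\check c}\simeq\check K_{\check c,c}$.

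The statements on Betti numbers follow by proper base change. Finally, we may enlarge $R$ so that $S$ is defined over it. By Corollary \ref{cor: counts}, $h^{-1}(S)$ and $\check h^{-1}(S)$ then have the same number of points for every homomorphism from $R$ to a finite field. By Katz's theorem \cite[Appendix]{HRV}, their $E$-polynomials agree.
\end{proof}

We now specialize to Higgs bundles with poles. Let $D=p_1+\dots+p_s$ be a reduced divisor with $s$ even and $s\ge2$. If $g=0$, we require $s\geq4$. Then $L=K_C(D)$ satisfies Assumption \ref{ass}, and the residue trivializes the fiber of $L$ at each $p_i$.

\begin{defn}
A tuple $\lambda=(\lambda_1,\dots,\lambda_s)$ of regular elements of $\ft$ is \emph{generic} if
\[
\xi(w_1\lambda_1+\dots+w_s\lambda_s)\neq0
\]
for all fundamental weights $\xi$ and all $w_1,\dots,w_s\in W$.
\end{defn}

This condition is the same for $G$ and $\check G$. Let $N(\lambda)$ be the moduli space of all $L$-twisted $G(\R)$-Higgs bundles whose residue at $p_i$ is conjugate to $\lambda_i$ for each $i$. Define $\check N(\lambda)$ in the same way.

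\begin{cor}\label{cor: residues}
If $\lambda$ is generic, then $N(\lambda)$ and $\check N(\lambda)$ have the same Betti numbers and the same $E$-polynomial.
\end{cor}

\begin{proof}
Let $S\subset A$ be the set of sections whose value at $p_i$ is the image of $\lambda_i$ in $\fc$, for each $i$. The elements of $\fp$ with the same invariants as $\lambda_i$ form a single $H$-orbit \cite{KR}. So $N(\lambda)$ parametrizes all $G(\R)$-Higgs bundles over $S$, and it suffices to show that $S\subset A^{\ani}$.

Let $a\in S$. The cameral cover is \'etale over the points $p_i$. Suppose that $\ft^{W_a}\neq0$. Then $W_a$ lies in a proper parabolic subgroup of $W$, and after conjugation it fixes a fundamental weight $\xi$. Apply $\xi$ to the tautological section of $\ft\otimes L$ on the corresponding component of $\widetilde C_a$. The result is $W_a$-invariant, so it descends to a section of $K_C(D)$ on $C$. Its residues are $\xi(w_i\lambda_i)$ for some $w_i\in W$. These sum to zero by the residue theorem, which contradicts genericity.
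\end{proof}

\begin{rem}
For purely imaginary $\lambda$, the correspondence of \cite{BGM} relates the points of $N(\lambda)$ to representations of $\pi_1(C\setminus D)$ in $G(\R)$ with prescribed loxodromic conjugacy classes at the punctures. We have not used this.
\end{rem}

\begin{rem}\label{rem: parity}
Theorem \ref{thm: main} fails when $\deg L>2g-2$ is odd, already for $G=\SL_2$. An $\SL(2,\R)$-Higgs bundle is a line bundle $M$ with sections of $M^{\otimes2}\otimes L$ and $M^{\otimes-2}\otimes L$. Over $A^{\ani}$ both sections are nonzero, and there is one component for each value of $\deg M$ with $|2\deg M|<\deg L$. This gives $\deg L$ components. For $\PGL(2,\R)$, the bundles with $w_1=0$ are described in the same way, with $M^{\otimes2}$ replaced by an arbitrary line bundle taken up to inversion. These alone give $\deg L+1$ components.
\end{rem}

\section{\texorpdfstring{The Groups $\Sp(2n,\R)$ and $\SO(n,n+1)$}{The Groups Sp(2n,R) and SO(n,n+1)}}

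We close by making the theorem explicit for $G=\Sp_{2n}$ and $\check G=\SO_{2n+1}$, whose Lie algebras are not isomorphic when $n\ge3$.

On the symplectic side, $H=\GL_n$. A point of $N$ is a triple $(V,\beta,\gamma)$, where $V$ is a vector bundle of rank $n$ and
\[
\beta\in H^0(C,\Sym^2V\otimes L),\qquad\gamma\in H^0(C,\Sym^2V^*\otimes L).
\]
The group $\pi_1(G)$ is trivial. The nontrivial element of $Z$ acts by $(V,\beta,\gamma)\mapsto(V^*,\gamma,\beta)$, which reverses the sign of the Toledo invariant $\deg V$. We denote its eigenspaces on cohomology by a superscript $\pm$.

On the orthogonal side, $\check H=S(\mathrm O_n\times\mathrm O_{n+1})$. A point of $\check N$ consists of orthogonal bundles $U$ and $U'$ of ranks $n$ and $n+1$, with identified determinants, together with a map $U\to U'\otimes L$. The center is trivial, and the topological type is $w_2(U)+w_2(U')\in\Z/2$. We write $\check N^0$ and $\check N^1$ for the two corresponding subspaces. Theorem \ref{thm: main} takes the following form.

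\begin{cor}
For generic $\lambda$ and all $i$, there are isomorphisms
\[
H^i\big(N(\lambda),\Q\big)^+\simeq H^i\big(\check N^0(\lambda),\Q\big),\qquad
H^i\big(N(\lambda),\Q\big)^-\simeq H^i\big(\check N^1(\lambda),\Q\big).
\]
The same holds for the spaces $N$ and $\check N$ over $A^{\ani}$, for every $L$ satisfying Assumption \ref{ass}.
\end{cor}

\begin{thebibliography}{GWZ20b}

\bibitem[AOV08]{AOV} D.~Abramovich, M.~Olsson, and A.~Vistoli, \emph{Tame stacks in positive characteristic}, Ann. Inst. Fourier \textbf{58} (2008), 1057--1091.

\bibitem[BBD82]{BBD} A.~Beilinson, J.~Bernstein, and P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque \textbf{100} (1982).

\bibitem[BGM20]{BGM} O.~Biquard, O.~Garc\'ia-Prada, and I.~Mundet i Riera, \emph{Parabolic Higgs bundles and representations of the fundamental group of a punctured surface into a real group}, Adv. Math. \textbf{372} (2020), 107305.

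\bibitem[BS16]{BS16} D.~Baraglia and L.~P. Schaposnik, \emph{Real structures on moduli spaces of Higgs bundles}, Adv. Theor. Math. Phys. \textbf{20} (2016), 525--551.

\bibitem[BS19]{BS19} D.~Baraglia and L.~P. Schaposnik, \emph{Cayley and Langlands type correspondences for orthogonal Higgs bundles}, Trans. Amer. Math. Soc. \textbf{371} (2019), 7451--7492.

\bibitem[CZ17]{CZ} T.-H. Chen and X.~Zhu, \emph{Geometric Langlands in prime characteristic}, Compos. Math. \textbf{153} (2017), 395--452.

\bibitem[DG02]{DG} R.~Donagi and D.~Gaitsgory, \emph{The gerbe of Higgs bundles}, Transform. Groups \textbf{7} (2002), 109--153.

\bibitem[DL02]{DL} J.~Denef and F.~Loeser, \emph{Motivic integration, quotient singularities and the McKay correspondence}, Compositio Math. \textbf{131} (2002), 267--290.

\bibitem[DP12]{DP} R.~Donagi and T.~Pantev, \emph{Langlands duality for Hitchin systems}, Invent. Math. \textbf{189} (2012), 653--735.

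\bibitem[Edi92]{Edi} B.~Edixhoven, \emph{N\'eron models and tame ramification}, Compositio Math. \textbf{81} (1992), 291--306.

\bibitem[Fal93]{Fal} G.~Faltings, \emph{Stable $G$-bundles and projective connections}, J. Algebraic Geom. \textbf{2} (1993), 507--568.

\bibitem[Gol88]{Gol} W.~M. Goldman, \emph{Topological components of spaces of representations}, Invent. Math. \textbf{93} (1988), 557--607.

\bibitem[GWZ20a]{GWZ1} M.~Groechenig, D.~Wyss, and P.~Ziegler, \emph{Mirror symmetry for moduli spaces of Higgs bundles via $p$-adic integration}, Invent. Math. \textbf{221} (2020), 505--596.

\bibitem[GWZ20b]{GWZ2} M.~Groechenig, D.~Wyss, and P.~Ziegler, \emph{Geometric stabilisation via $p$-adic integration}, J. Amer. Math. Soc. \textbf{33} (2020), 807--873.

\bibitem[Hit87]{Hit87} N.~J. Hitchin, \emph{The self-duality equations on a Riemann surface}, Proc. London Math. Soc. (3) \textbf{55} (1987), 59--126.

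\bibitem[Hit92]{Hit92} N.~J. Hitchin, \emph{Lie groups and Teichm\"uller space}, Topology \textbf{31} (1992), 449--473.

\bibitem[HRV08]{HRV} T.~Hausel and F.~Rodriguez-Villegas, \emph{Mixed Hodge polynomials of character varieties}, with an appendix by N.~M. Katz, Invent. Math. \textbf{174} (2008), 555--624.

\bibitem[HT03]{HT} T.~Hausel and M.~Thaddeus, \emph{Mirror symmetry, Langlands duality, and the Hitchin system}, Invent. Math. \textbf{153} (2003), 197--229.

\bibitem[KR71]{KR} B.~Kostant and S.~Rallis, \emph{Orbits and representations associated with symmetric spaces}, Amer. J. Math. \textbf{93} (1971), 753--809.

\bibitem[Lau87]{Lau} G.~Laumon, \emph{Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{65} (1987), 131--210.

\bibitem[LW21]{LW} F.~Loeser and D.~Wyss, \emph{Motivic integration on the Hitchin fibration}, Algebr. Geom. \textbf{8} (2021), 196--230.

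\bibitem[Mil06]{Mil} J.~S. Milne, \emph{Arithmetic duality theorems}, 2nd ed., BookSurge, 2006.

\bibitem[MS21]{MS} D.~Maulik and J.~Shen, \emph{Endoscopic decompositions and the Hausel--Thaddeus conjecture}, Forum Math. Pi \textbf{9} (2021), e8.

\bibitem[Ng\^o10]{Ngo} B.~C. Ng\^o, \emph{Le lemme fondamental pour les alg\`ebres de Lie}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{111} (2010), 1--169.

\bibitem[Sch13]{Sch13} L.~P. Schaposnik, \emph{Spectral data for $G$-Higgs bundles}, D.Phil. thesis, University of Oxford, 2013.

\bibitem[Sch18]{Sch18} L.~P. Schaposnik, \emph{A geometric approach to orthogonal Higgs bundles}, Eur. J. Math. \textbf{4} (2018), 1390--1411.

\bibitem[SGA4]{SGA4} M.~Artin, A.~Grothendieck, and J.-L. Verdier, \emph{Th\'eorie des topos et cohomologie \'etale des sch\'emas}, Tome 3, Lecture Notes in Math. 305, Springer, 1973.

\bibitem[Xia97]{Xia} E.~Z. Xia, \emph{Components of $\mathrm{Hom}(\pi_1,\mathrm{PGL}(2,\R))$}, Topology \textbf{36} (1997), 481--499.

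\bibitem[Yas17]{Yas} T.~Yasuda, \emph{The wild McKay correspondence and $p$-adic measures}, J. Eur. Math. Soc. \textbf{19} (2017), 3709--3734.

\end{thebibliography}

\end{document}
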